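\documentclass[12pt,reqno]{amsart}

\usepackage[hmargin=2cm,bmargin=2cm,tmargin=2.5cm]{geometry}
\usepackage{amssymb,mathtools,enumerate,parskip,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\title[Almost linear time solvers for frames, trusses and plates]
{Rigid joints and almost linear time solvers\\ for elastic frames, trusses and plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that the equilibrium equations of a frame of $m$ beams with
  rigid joints can be solved to relative accuracy $\eps$ in
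  $m^{1+o(1)}\log(1/\eps)$ arithmetic operations.  The graph of the
  frame and the Young moduli of its beams are arbitrary; we only bound
  the ratio of the largest length to the smallest thickness.  The proof
  writes the state of a joint as an infinitesimal rigid motion.  In this
  variable a frame is locally comparable to a graph Laplacian.

  Two further applications are given.  We obtain the same running time
  for stiffly connected trusses and piecewise linear elasticity on
  well-shaped quasi-uniform meshes of arbitrary domains, in every fixed
  dimension, and for Kirchhoff plates with arbitrary stiffness contrast.
  Earlier combinatorial solvers for trusses had exponent $5/4$ in the
  plane and, under convexity assumptions, $5/3$ in space.
\end{abstract}

\maketitle

\section{Introduction}

Computing the deformation of a loaded structure is a basic task of
engineering, and its worst-case cost is a natural question for the
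theory of algorithms.  For scalar problems the answer is known.  Systems
with a graph Laplacian can be solved in nearly linear time
\cite{ST14,KS16}, and this covers scalar elliptic equations on
well-shaped meshes of any domain \cite{BHV08}.  Whether elasticity can
be treated at a comparable speed has been a standing question since the
work of Daitch and Spielman \cite{DS07} and of Shklarski and Toledo
\cite{ShT08}.

The standard test case is a truss formed by the edges of a simplicial
mesh with $n$ vertices.  One assumes that the simplices are well shaped,
of comparable size, and stiffly connected, meaning that they are joined
through facets around each vertex.  Some such hypothesis is needed, since
Kyng and Zhang \cite{KZ20} showed that unrestricted planar trusses are as
hard as general linear systems.  In the plane, the algorithm of
\cite{DS07} has running time $n^{5/4}$ up to logarithms.  In space, Kyng,
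Peng, Schwieterman and Zhang \cite{KPSZ18} obtained
$O(k^{1/3}n^{5/3}\log(1/\eps))$ for a union of $k$ convex pieces of
bounded aspect ratio.  Nested dissection \cite{LRT79} has exponents $3/2$
and $2$ in dimensions two and three.  These become $\varpi/2$ and
$2\varpi/3$ with matrix multiplication of exponent $\varpi$.  Multilevel
methods for solids \cite{VMB96,KoS22} and domain decomposition for
networks \cite{GHM24} are very effective, but the optimal bounds known to
us require assumptions on the shape or homogeneity of the structure.

In this paper we lower the exponent to $1+o(1)$ in every fixed dimension,
with no assumption on the shape or topology of the body
(Theorem~\ref{thm:mesh}).  To the best of our knowledge this is the first
such bound, even in the plane.  Our overhead is
$\exp(O(\sqrt{\log n\log\log n}))$, so we determine the exponent but do
not reach the polylogarithmic overhead of Laplacian solvers.

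Our starting point is the description of a rigid joint given by
Berkolaiko and Ettehad \cite{BE22}: all beams at the joint share one
displacement vector and one linearized rotation vector.  We combine these
two vectors into a rigid motion of the whole space.  The energy of a beam
is then a positive definite function of the \emph{difference} of the
motions at its ends, just as the energy of a resistor is a function of a
potential difference.  We solve frames first, and reach trusses by welding
their joints.  An auxiliary energy of this kind, with rotations attached
to mesh vertices, is used in the algebraic multigrid method of Kogler and
Sch\"oberl \cite{KoS22}; rigid motions attached to elements already appear
in \cite{DS07,ShT08}.

The other tools are also known: approximate Gaussian elimination
\cite{KS16,DKPRS17}, shifted grids \cite{HM85}, recursive Chebyshev
iteration \cite{AV89,ST14} and the fictitious space lemma \cite{Ne91}.  A
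trade-off between branching and depth similar to ours occurs in
\cite{CKP17}.  The new step is Lemma~\ref{lem:coarsen}, which shrinks a
frame by a factor of almost $L$ at the price of $O(L)$ iterations and
returns an object of the same kind.  The proof of a standard lemma on
iteration is placed in the Appendix, and remaining questions are
collected in Section~\ref{sec:outlook}.

\section{Elasticity of frames in terms of rigid motions}

Throughout, running time is the number of exact arithmetic operations,
comparisons and roundings to an integer.  For a positive semidefinite
matrix $K$ we write $\|g\|_K^2=g^TKg$.  To \textbf{solve $K$ to accuracy
$\eps$}, where $0<\eps\le1/2$, means: given $f=Kg$, to find $\tilde g$
with $\|\tilde g-g\|_K\le\eps\|g\|_K$.

\subsection{Rigid joints and the energy of a beam}

Let $e$ be a straight beam of length $\ell_e$ in $\bR^3$, running from
the joint $p$ to the joint $q$.  Let $\{\vec i,\vec j,\vec k\}$ be its
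right-handed material basis, with $\vec i$ along the axis.  Its axial,
lateral and angular displacements $u,w,v,\eta$ have the Euler--Bernoulli
energy
\begin{equation}
  \label{eq:EB}
  \int_0^{\ell_e}\big(a_e|v''|^2+b_e|w''|^2+c_e|u'|^2+\tau_e|\eta'|^2\big)\,ds
\end{equation}
with positive constants $a_e,b_e,c_e,\tau_e$.  By \cite[Section~3]{BE22},
a joint $p$ is rigid when the two vectors
\begin{equation}
  \label{eq:joint}
  g_p=u\vec i+w\vec j+v\vec k,\qquad
  \omega_p=\eta\vec i-v'\vec j+w'\vec k
\end{equation}
are the same for all beams ending at $p$.  If $x_p$ is the position of
the joint, we record these data as the infinitesimal rigid motion
\begin{equation}
  \label{eq:motion}
  t_p(x)=g_p+\omega_p\times(x-x_p),\qquad x\in\bR^3 .
\end{equation}

\begin{lem}
  \label{lem:beam}
  Let $\delta$ be the value of $t_q-t_p$ at the midpoint of $e$ and let
  $\theta=\omega_q-\omega_p$.  The minimum of \eqref{eq:EB} for given
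  $t_p$ and $t_q$ is
  \begin{equation}
    \label{eq:beam}
    \cU_e=\frac{c_e}{\ell_e}(\delta\cdot\vec i)^2
    +\frac{12b_e}{\ell_e^3}(\delta\cdot\vec j)^2
    +\frac{12a_e}{\ell_e^3}(\delta\cdot\vec k)^2
    +\frac{\tau_e}{\ell_e}(\theta\cdot\vec i)^2
    +\frac{a_e}{\ell_e}(\theta\cdot\vec j)^2
    +\frac{b_e}{\ell_e}(\theta\cdot\vec k)^2 .
  \end{equation}
\end{lem}

\begin{proof}
  Subtracting a rigid motion does not change \eqref{eq:EB}, so we may take
  $t_p=0$.  With $\ell=\ell_e$, equation \eqref{eq:joint} prescribes zero
  data at $s=0$, and at $s=\ell$ it prescribes
  \begin{equation*}
    u=\delta\cdot\vec i,\quad \eta=\theta\cdot\vec i,\quad
    w'=\theta\cdot\vec k,\quad v'=-\theta\cdot\vec j,\quad
    w-\tfrac\ell2w'=\delta\cdot\vec j,\quad
    v-\tfrac\ell2v'=\delta\cdot\vec k .
  \end{equation*}
  The minimizing $u,\eta$ are linear and the minimizing $v,w$ are cubic.
  A cubic with $w(0)=w'(0)=0$ satisfies
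  $\int_0^\ell|w''|^2=\ell^{-1}w'(\ell)^2
  +12\ell^{-3}\big(w(\ell)-\frac\ell2w'(\ell)\big)^2$, which gives
  \eqref{eq:beam}.
\end{proof}

The \textbf{stiffness matrix} of a frame is the matrix of $\sum_e\cU_e$
in the variables $t_p$, with $t_p=0$ at clamped joints.  Its rows express
the balance of forces and moments at the other joints.

\subsection{Joint forms}

We now keep only those features of \eqref{eq:beam} that will survive
coarsening.  Fix a dimension $d$ and a linear space $\cR$ of affine maps
from $\bR^d$ to a Euclidean space, together with a basis of $\cR$.  The
main example is the space of infinitesimal rigid motions of $\bR^d$.  For
$x\in\bR^d$ and $h>0$, define a Euclidean norm on $\cR$ by
\begin{equation*}
  \|t\|_{x,h}^2=|t(x)|^2+h^2|Dt|^2,
\end{equation*}
where $|Dt|$ is the Frobenius norm of the constant derivative.  Since
$|t(y)|^2\le2|t(x)|^2+2|x-y|^2|Dt|^2$, we have
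\begin{align}
  \label{eq:move}
  \tfrac13\|t\|_{x,h}^2&\le\|t\|_{y,h}^2\le3\|t\|_{x,h}^2
  &&\text{if }|x-y|\le h,\\
  \label{eq:scale}
  \|t\|_{x,h}^2&\le\|t\|_{x,H}^2\le(H/h)^2\|t\|_{x,h}^2
  &&\text{if }H\ge h.
\end{align}

\begin{defn}
  \label{def:form}
  Let $V$ be a finite set of \textbf{joints} with positions
  $x_p\in\bR^d$, and let $\circ$ be an extra vertex without a position,
  called the \textbf{ground}.  Let $E$ be a finite list of edges
  $e=(p,q)$ with $p\in V$, $q\in V\cup\{\circ\}$, $q\ne p$, and weights
  $\mu_e>0$.  Suppose that $|x_p-x_q|\le h$ for every edge between two
  joints.  Then
  \begin{equation}
    \label{eq:form}
    Q(t)=\sum_{e=(p,q)\in E}\mu_e\|t_p-t_q\|_{x_p,h}^2,
    \qquad t\in\cR^V,\quad t_\circ=0,
  \end{equation}
  is called a \textbf{joint form at scale $h$}.
\end{defn}

Edges may cross or be repeated, and joints may share a position.  A joint
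that meets no edge contributes zero rows and columns and is discarded.
The matrix of $Q$ can therefore be applied to a vector in $O(|E|)$
operations.

\section{Joint forms and their approximate inverses}

\subsection{The main result}

Stiffness matrices of unsupported structures are singular, and the next
definition allows for this.

\begin{defn}
  A symmetric matrix $Z$ is an \textbf{approximate inverse} of a positive
  semidefinite matrix $A$ if $\frac12A\preceq AZA\preceq\frac32A$.
\end{defn}

Put $s(m)=\sqrt{\log m\log\log m}$ for $m\ge16$.  In this section all
implied constants depend only on $d$ and $\cR$.

\begin{thm}
  \label{thm:main}
  Let $A$ be the matrix of a joint form with at most $m$ edges, $m\ge16$.
  There is a randomized algorithm that uses $m(\log m)^{O(1)}$ operations
  and, with probability at least $1-1/m$, constructs an approximate
  inverse of $A$ that can be applied to any vector in $m\,e^{O(s(m))}$
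  operations.  Consequently, $A$ can be solved to accuracy $\eps$ in
  \begin{equation*}
    m\,e^{O(s(m))}\log(1/\eps)=m^{1+o(1)}\log(1/\eps)
  \end{equation*}
  operations.
\end{thm}

\begin{remark}
  The bound does not involve the weights, the diameter of the structure,
  or the sizes of its separators.  Nor does it follow from the solver for
  connection Laplacians in \cite{KLPSS16}, which needs orthogonal
  transport along edges.  In the variables \eqref{eq:joint} the transport
  is the shear $(g,\omega)\mapsto(g+\omega\times(x_q-x_p),\omega)$.
\end{remark}

\begin{remark}
  Here is an informal account of the proof.  If all norms in
  \eqref{eq:form} were the same, $Q$ would be a sum of copies of one
  graph Laplacian.  Raise the scale from $h$ to $Lh$, which makes every
  beam more resistant to bending.  By \eqref{eq:scale} this changes $Q$
  by a factor of at most $L^2$, and so costs $O(L)$ Chebyshev iterations.
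  By \eqref{eq:move} the new norms are comparable throughout any cube of
  side $Lh$.  Scalar elimination then removes the interiors of the cubes
  and leaves a joint form with about $m/L$ edges.  The two factors of $L$
  cancel.
\end{remark}

We need two tools.  The first combines the fictitious space lemma with
Chebyshev iteration; its proof is in Appendix~\ref{sec:cheb}.

\begin{lem}
  \label{lem:transfer}
  Let $K$ and $B$ be positive semidefinite matrices and $\Pi$ a surjective
  linear map such that, for known $0<\alpha\le\beta$ and all $g$,
  \begin{equation}
    \label{eq:transfer}
    \alpha\|g\|_K^2\le\min_{\Pi t=g}\|t\|_B^2\le\beta\|g\|_K^2 .
  \end{equation}
  Let $Z$ be an approximate inverse of $B$ and let $0<\eps\le1/2$.  Then
  there is a symmetric matrix $Z_\eps$ with
  $\|Z_\eps Kg-g\|_K\le\eps\|g\|_K$ for all $g$.  It can be applied to a
  vector using $O(\sqrt{\beta/\alpha}\,\log(1/\eps))$ vector operations
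  and products with $K$, $Z$, $\Pi$ and $\Pi^T$.  The matrix $Z_{1/2}$ is
  an approximate inverse of $K$.
\end{lem}

The second tool is the approximate partial Cholesky factorization of
Durfee, Kyng, Peebles, Rao and Sachdeva \cite[Section~4]{DKPRS17}, which
builds on \cite{KS16}.  We state it with constant accuracy and without
specifying the powers of the logarithm.  The \textbf{Laplacian form} of a
weighted graph is $\sum_{(p,q)}\mu_{pq}(\xi_p-\xi_q)^2$.

\begin{thm}[\cite{DKPRS17}]
  \label{thm:cholesky}
  There is an absolute constant $c$ with the following property.  Let
  $\cL$ be the Laplacian form of a connected multigraph with $m\ge1$ edges
  of positive weight.  Let its vertices be partitioned into $F$ and
  $C\ne\emptyset$, and let $0<\delta\le1/2$.  With probability at least
  $1-\delta$, a randomized algorithm using $O(m\log^c(m/\delta))$
  operations returns numbers $\kappa_p>0$ and linear functionals
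  $\lambda_p$, $p\in F$, and the Laplacian form $\cS$ of a weighted graph
  on $C$, such that
  \begin{enumerate}[(i)]
  \item for all real vectors $\xi$,
    \begin{equation}
      \label{eq:cholesky}
      \tfrac12\cL(\xi)\le\sum_{p\in F}\kappa_p\lambda_p(\xi)^2+\cS(\xi|_C)
      \le2\cL(\xi);
    \end{equation}
  \item the $\lambda_p$ have $O(m\log^c(m/\delta))$ nonzero coefficients in
    total, and their coefficients at the vertices of $F$ form an invertible
    triangular matrix in a known ordering;
  \item $\cS$ has $O(|C|\log^c(m/\delta))$ edges.
  \end{enumerate}
\end{thm}

Inequality \eqref{eq:cholesky} remains true when the $\xi_p$ lie in a
Euclidean space and squares are replaced by squared norms.  To see this,
apply it to each coordinate in an orthonormal basis and add.

\subsection{Coarsening a joint form}

Fix $m\ge16$ and put $\Lambda=c_0\log^{c_0}m$, where $c_0$ is a
sufficiently large constant.

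\begin{lem}
  \label{lem:coarsen}
  Let $Q$ be a joint form at scale $h$ with $m_0\le m$ edges, and let
  $L\ge1$ be an integer.  With probability at least $1-m^{-2}$, one can
  construct in $O(\Lambda m_0+L)$ operations a joint form $Q_1$ at scale
  $H=dLh$ with at most $\Lambda m_0/L$ edges, with the following property.
  If $Q_1$ has an approximate inverse that can be applied in $T_1$
  operations, then $Q$ has one that can be applied in at most
  \begin{equation}
    \label{eq:recursion}
    c_1L\,(\Lambda m_0+T_1)
  \end{equation}
  operations, where $c_1\ge1$ is a constant.  The latter is obtained
  explicitly from the former and the data of the construction.
\end{lem}

\begin{proof}
  The first step is to cut the frame.  For $j=0,\dots,L-1$, tile $\bR^d$ by
  the half-open cubes
  \begin{equation*}
    jh\,(1,\dots,1)+Lh\,\big(z+[0,1)^d\big),\qquad z\in\mathbb Z^d .
  \end{equation*}
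  An edge between two joints is \emph{cut} if its ends lie in different
  cubes.  Edges to the ground are never cut.  In each coordinate the ends
  of an edge span a half-open interval of length at most $h$, which
  contains at most one multiple of $h$.  Hence an edge is cut for at most
  $d$ values of $j$.  In $O(m_0+L)$ operations we find a $j$ for which the
  set $E_*$ of cut edges satisfies $|E_*|\le dm_0/L$.

  Call a \emph{piece} a connected component $P$ of the graph formed by the
  joints and the uncut edges between them.  Let $E_P$ consist of the edges
  of $P$ and the edges from $P$ to the ground.  Let $z_P$ be the position
  of some joint of $P$.  Each piece lies in a single cube, so any two of
  its joints are at distance at most $H$.

  The second step is to use one norm on each piece.  Define
  \begin{equation*}
    Q'(t)=\sum_P\ \sum_{e=(p,q)\in E_P}\mu_e\|t_p-t_q\|_{z_P,H}^2
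    +\sum_{e=(p,q)\in E_*}\mu_e\|t_p-t_q\|_{x_p,H}^2 .
  \end{equation*}
  Applying \eqref{eq:scale}, and then \eqref{eq:move} at scale $H$, to
  each term gives
  \begin{equation}
    \label{eq:QQ}
    \tfrac13Q\le Q'\le3d^2L^2Q .
  \end{equation}

  The third step is elimination.  Let $C_P$ consist of the ends of cut
  edges that lie in $P$, together with $\circ$ if $P$ has an edge to the
  ground.  If this set is empty, let $C_P$ be one arbitrary joint of $P$.
  Put $F_P=P\setminus C_P$.  For each piece with $E_P\neq\emptyset$, apply
  Theorem~\ref{thm:cholesky} with $\delta=m^{-3}$ to the connected graph
  with edges $E_P$ and the vertex set $C_P$.  Denote the output by
  $\kappa_p,\lambda_p,\cS_P$.  A piece with $E_P=\emptyset$ is a single
  joint of $C_P$, and for it we put $\cS_P=0$.  There are at most $m$
  calls, so all of them succeed with probability at least $1-m^{-2}$.
  Their total cost is $O(\Lambda m_0)$.

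  Let $C$ be the set of all joints belonging to some $C_P$.  Let $Q_1$ be
  the joint form on $C$ at scale $H$ whose weighted edges are those of
  $E_*$ and those of all the $\cS_P$.  Every such edge between two joints
  has length at most $H$, as Definition~\ref{def:form} requires.  The form
  $\cS_P$ has edges only if $|C_P|\ge2$.  In that case at least half of
  the elements of $C_P$ are ends of cut edges.  The sum of $|C_P|$ over
  these pieces is thus at most $4|E_*|$, and by part (iii) of
  Theorem~\ref{thm:cholesky} the form $Q_1$ has at most $\Lambda m_0/L$
  edges.

  Now set, with $t_\circ=0$,
  \begin{equation*}
    Q''(t)=\sum_P\sum_{p\in F_P}\kappa_p\|\lambda_p(t)\|_{z_P,H}^2+Q_1(t|_C).
  \end{equation*}
  We pass from $Q'$ to $Q''$ by two changes.  On each piece we apply
  \eqref{eq:cholesky} in the Euclidean space $(\cR,\|\cdot\|_{z_P,H})$,
  which costs a factor $2$.  Then, for each edge $(p,q)$ of $\cS_P$, we move
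  the base point of the norm from $z_P$ to $x_p$, which costs a factor $3$.
  Therefore $\frac16Q'\le Q''\le6Q'$, and \eqref{eq:QQ} yields
  \begin{equation}
    \label{eq:QB}
    \tfrac1{18}Q\le Q''\le18d^2L^2Q .
  \end{equation}

  The last step is to invert $Q''$.  By part (ii) of
  Theorem~\ref{thm:cholesky}, the map
  \begin{equation*}
    U\colon t\mapsto\big((\lambda_p(t))_{p\in V\setminus C},\ t|_C\big)
  \end{equation*}
  is invertible and triangular, with $O(\Lambda m_0)$ nonzero entries.  The
  matrix of $Q''$ is $B=U^T(G\oplus A_1)U$.  Here $A_1$ is the matrix of
  $Q_1$, and $G$ is positive definite and block diagonal with blocks of
  size $\dim\cR$.  Given an approximate inverse $Z_1$ of $A_1$, put
  $Z=U^{-1}(G^{-1}\oplus Z_1)U^{-T}$.  Then
  \begin{equation*}
    BZB=U^T(G\oplus A_1Z_1A_1)U,
  \end{equation*}
  so $Z$ is an approximate inverse of $B$.  It can be applied in
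  $O(\Lambda m_0)+T_1$ operations.  Use Lemma~\ref{lem:transfer} with $K$
  the matrix of $Q$, with $\Pi$ the identity and with $\eps=1/2$.  By
  \eqref{eq:QB} we have $\sqrt{\beta/\alpha}=18dL$, which proves
  \eqref{eq:recursion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Write $s=s(m)$ and choose $L=\lceil\Lambda e^s\rceil$.  Starting from the
  given form $Q_0$, apply Lemma~\ref{lem:coarsen} repeatedly, with the same
  $m$ and $L$, to obtain $Q_1,Q_2,\dots$.  The form $Q_j$ has
  \begin{equation*}
    m_j\le(\Lambda/L)^jm\le e^{-js}m
  \end{equation*}
  edges.  Hence $Q_J=0$ for some $J\le1+s^{-1}\log m$, and the zero matrix
  is an approximate inverse of $Q_J$.  The construction fails with
  probability at most $Jm^{-2}\le1/m$.  Its cost is
  $O(J\Lambda m+JL)=m(\log m)^{O(1)}$.

  By \eqref{eq:recursion}, the resulting approximate inverse of $Q_0$ can
  be applied in at most
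  \begin{equation*}
    \sum_{j=0}^{J-1}(c_1L)^{j+1}\Lambda m_j
    \le c_1L\Lambda m\sum_{j=0}^{J-1}(c_1\Lambda)^j
    \le mJL\,(c_1\Lambda)^J
  \end{equation*}
  operations.  Since $\log\Lambda=O(\log\log m)$, we have $\log(JL)=O(s)$
  and
  \begin{equation*}
    J\log(c_1\Lambda)
    =O\Big(\log\log m+\frac{\log m\,\log\log m}{s}\Big)=O(s).
  \end{equation*}
  This proves the first assertion.  The second is
  Lemma~\ref{lem:transfer} with $K=B=A$.
\end{proof}

\section{Frames, trusses and plates}

\subsection{Euler--Bernoulli frames}

Consider a frame in $\bR^3$ with rigid joints, any of which may be
clamped.  Let $h$ be the length of its longest beam.  Let $\sigma\ge1$ be
such that, for every beam $e$, the six numbers
\begin{equation}
  \label{eq:six}
  \frac{c_e}{\ell_e},\quad\frac{12b_e}{\ell_e^3},\quad\frac{12a_e}{\ell_e^3},
  \quad\frac{\tau_e}{\ell_eh^2},\quad\frac{a_e}{\ell_eh^2},\quad
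  \frac{b_e}{\ell_eh^2}
\end{equation}
lie within a factor $\sigma^2$ of one another.  Different beams are not
compared.  For round isotropic rods of radii $\varrho_e\le\ell_e$ one can
take $\sigma=O(h/\min_e\varrho_e)$, whatever their Young moduli.

\begin{cor}
  \label{cor:frame}
  With probability at least $1-1/m$, the stiffness matrix of a frame with
  $m\ge16$ beams can be solved to accuracy $\eps$ in
  $\sigma\,m\,e^{O(s(m))}\log(1/\eps)$ operations.
\end{cor}

\begin{proof}
  Replace every clamped joint by the ground and delete the beams with two
  clamped ends.  Let $\mu_e$ be the smallest of the numbers \eqref{eq:six},
  and let $Q$ be the resulting joint form at scale $h$ on the space of
  rigid motions.  In the notation of Lemma~\ref{lem:beam},
  $|D(t_q-t_p)|^2=2|\theta|^2$.  Equations \eqref{eq:beam} and
  \eqref{eq:move} therefore give
  $\frac16Q\le\sum_e\cU_e\le3\sigma^2Q$.  Apply Theorem~\ref{thm:main} and
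  Lemma~\ref{lem:transfer}.
\end{proof}

\subsection{Trusses and linear elasticity}

Let $d\ge2$, and let $\cR$ be the space of maps $x\mapsto g+\Omega x$ of
$\bR^d$ with $\Omega$ skew symmetric.  Consider a finite family of
$d$-simplices in $\bR^d$ with $n$ vertices $x_p$.  The vertices of some of
the facets, possibly none, are declared clamped.  The unknowns are the
displacements $g_p\in\bR^d$, with $g_p=0$ at clamped vertices.  For a
simplex $T$ put
\begin{equation}
  \label{eq:rho}
  \rho_T(g)^2=\min_{r\in\cR}\sum_{p\in T}|g_p-r(x_p)|^2 .
\end{equation}
The energy is a sum $\cE=\sum_T\cE_T$ of quadratic forms, each depending
only on the displacements of the vertices of $T$.  We assume the
following, with a constant $\gamma\ge1$ and given numbers $h,\mu_T>0$.
\begin{enumerate}[(M1)]
\item Every simplex has diameter at most $h$ and contains a ball of radius
  $h/\gamma$.
\item Every vertex belongs to at most $\gamma$ simplices.
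\item Any two simplices containing a vertex $p$ are joined by a chain of
  simplices containing $p$ in which consecutive members share a facet.
\item $\gamma^{-1}\mu_T\rho_T^2\le\cE_T\le\gamma\mu_T\rho_T^2$, and
  $\mu_T\le\gamma\mu_{T'}$ whenever $T$ and $T'$ share a vertex.
\end{enumerate}
If the simplices do not overlap, (M2) follows from (M1) after increasing
$\gamma$.

\begin{thm}
  \label{thm:mesh}
  Assume \textup{(M1)--(M4)} and $n\ge16$.  With probability at least
  $1-1/n$, the matrix of $\cE$ can be solved to accuracy $\eps$ in
  $n\,e^{O(s(n))}\log(1/\eps)$ operations.  The implied constant depends
  only on $d$ and $\gamma$.
\end{thm}

\begin{proof}
  We weld the mesh into a frame.  Its joints are the unclamped vertices.
  For every simplex $T$ and every pair of its vertices that are not both
  clamped, we add an edge of weight $\mu_T$, replacing a clamped vertex by
  the ground.  This gives a joint form $Q$ at scale $h$ with $O(n)$ edges.
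  Put $t_p=0$ at clamped vertices and $(\Pi t)_p=t_p(x_p)$.  The map $\Pi$
  is surjective.  By Theorem~\ref{thm:main} and Lemma~\ref{lem:transfer},
  it suffices to show that $\min_{\Pi t=g}Q(t)$ is comparable to $\cE(g)$.
  We write $\lesssim$ for inequality up to a factor depending on $d$ and
  $\gamma$.

  Suppose that $\Pi t=g$.  Choose a vertex $p$ of $T$ and take $r=t_p$ in
  \eqref{eq:rho}.  Then
  \begin{equation*}
    \rho_T(g)^2\le\sum_{q\in T}|(t_q-t_p)(x_q)|^2
    \le\sum_{q\in T}\|t_q-t_p\|_{x_q,h}^2 .
  \end{equation*}
  By \eqref{eq:move} and (M4), $\cE(g)\le3\gamma Q(t)$.

  For the converse, note that for every facet $\Phi$ of a simplex of the
  mesh and every vertex $p$ of $\Phi$,
  \begin{equation}
    \label{eq:facet}
    \|r\|_{x_p,h}^2\lesssim\sum_{q\in\Phi}|r(x_q)|^2,\qquad r\in\cR .
  \end{equation}
  Indeed, if the right side vanishes, then the skew symmetric matrix $Dr$
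  has rank at most one.  Hence $Dr=0$ and $r=0$.  The constant is uniform
  because, after translating and rescaling to $h=1$, the simplices
  satisfying (M1) form a compact family.

  Given $g$, let $r_T$ be the minimizer in \eqref{eq:rho}.  If $T$ and $T'$
  share a facet containing $p$, then \eqref{eq:facet} gives
  \begin{equation}
    \label{eq:neighbors}
    \|r_T-r_{T'}\|_{x_p,h}^2\lesssim\rho_T(g)^2+\rho_{T'}(g)^2 .
  \end{equation}
  For each vertex $p$ choose a simplex $T(p)$ containing it.  If $p$ is
  clamped, choose one that has a clamped facet containing $p$.  For
  unclamped $p$ define
  \begin{equation*}
    t_p(x)=r_{T(p)}(x)+g_p-r_{T(p)}(x_p),
  \end{equation*}
  so that $\Pi t=g$.  Every vertex satisfies
  $\|t_p-r_{T(p)}\|_{x_p,h}^2\lesssim\rho_{T(p)}(g)^2$.  For unclamped
  vertices this is immediate from the definition, and for clamped ones it
  is \eqref{eq:facet}.  Following the chains in (M3), whose lengths are
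  bounded by (M2), we deduce from \eqref{eq:neighbors} that
  \begin{equation*}
    \|t_p-r_T\|_{x_p,h}^2\lesssim\sum_{T'\ni p}\rho_{T'}(g)^2
    \qquad\text{for all }T\ni p .
  \end{equation*}
  Thus, for two vertices $p,q$ of $T$,
  \begin{equation*}
    \mu_T\|t_p-t_q\|_{x_p,h}^2\lesssim
    \sum_{T'\ni p}\mu_{T'}\rho_{T'}(g)^2+\sum_{T'\ni q}\mu_{T'}\rho_{T'}(g)^2,
  \end{equation*}
  where we used \eqref{eq:move} and (M4).  When we sum over the edges of
  $Q$, each $T'$ occurs a bounded number of times.  Hence
  $Q(t)\lesssim\cE(g)$.
\end{proof}

\begin{exmp}
  A truss on a mesh satisfying (M1)--(M3) has the energy
  \begin{equation*}
    \sum_{pq}k_{pq}\Big((g_p-g_q)\cdot\frac{x_p-x_q}{|x_p-x_q|}\Big)^2,
  \end{equation*}
  summed over the edges of the mesh.  Suppose that the spring constants
  $k_{pq}>0$ of bars sharing a vertex have bounded ratios.  Divide the
  energy of each bar equally among the simplices containing it, and let
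  $\mu_T$ be any spring constant of $T$.  A simplex is infinitesimally
  rigid, so $\cE_T$ and $\rho_T^2$ have the same kernel.  Compactness, as
  for \eqref{eq:facet}, then gives (M4) for a suitable $\gamma$.
  Theorem~\ref{thm:mesh} therefore covers the trusses of \cite{DS07} and
  \cite{KPSZ18}.  It needs no decomposition into convex pieces and no
  bound on the aspect ratio of the body.
\end{exmp}

\begin{exmp}
  For piecewise linear finite elements,
  $\cE_T=\int_T\mathsf C\,e(g):e(g)\,dx$, where $e(g)$ is the symmetric
  gradient of the linear interpolant.  Suppose that on $T$ the eigenvalues
  of the elasticity tensor $\mathsf C$ are comparable to $\mu_Th^{2-d}$,
  and that neighboring $\mu_T$ are comparable.  The same argument gives
  (M4).  The Korn constant of the domain does not enter the running time.
\end{exmp}

\subsection{Kirchhoff plates}

Let $d=2$ and let $\cR$ be the space of scalar affine functions.  The
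reduced Hsieh--Clough--Tocher element \cite[Section~6.1]{Ci78} assigns to
the values and gradients at the vertices of a triangle $T$ a $C^1$
piecewise cubic function $y$ on its barycentric split.  The data at a
vertex $p$ form an element $t_p\in\cR$.  The bending energy is
$\sum_T\mu_T\int_T|D^2y|^2\,dx$, and $t_p=0$ at clamped vertices.

\begin{cor}
  \label{cor:plate}
  Suppose that $m\ge16$ triangles satisfy \textup{(M1)}, and let the
  stiffnesses $\mu_T>0$ be arbitrary.  With probability at least $1-1/m$,
  the matrix of the bending energy can be solved to accuracy $\eps$ in
  $m\,e^{O(s(m))}\log(1/\eps)$ operations.  The implied constant depends
  only on $\gamma$.
\end{cor}

\begin{proof}
  The element reproduces affine functions.  Hence $\int_T|D^2y|^2\,dx$
  vanishes exactly when the three $t_p$ coincide.  This form depends
  continuously on the vertices of $T$.  By scaling and compactness it is
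  comparable to $h^{-2}\sum\|t_p-t_q\|_{x_p,h}^2$, summed over the sides of
  $T$.  The bending energy is thus comparable to a joint form with at most
  $3m$ edges, and Theorem~\ref{thm:main} and Lemma~\ref{lem:transfer}
  apply.
\end{proof}

\section{Outlook}
\label{sec:outlook}

The first question is whether $e^{O(s(m))}$ can be replaced by a power of
$\log m$.  The two factors of $L$ in Lemma~\ref{lem:coarsen} balance
exactly, so even a constant loss per level accumulates.  A different
organization of the recursion seems to be needed.  We have also counted
exact operations only, and have not studied bit complexity or practical
performance.

A second direction concerns the hypotheses.  Theorem~\ref{thm:mesh}
excludes strongly graded meshes, large jumps of stiffness between
neighboring simplices, and nearly incompressible materials.  The results
of \cite{KZ20} indicate that one cannot expect to drop all such
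restrictions.  It would be useful to know which of them can be removed,
and whether the linear dependence on $\sigma$ in
Corollary~\ref{cor:frame} can be improved.

Finally, we used that the elements of $\cR$ are affine.  For an energy
whose local kernel contains quadratic polynomials, the analogue of
\eqref{eq:scale} has a fourth power.  The number of iterations then
exceeds the reduction in size, and the present method gives no almost
linear bound.

\appendix

\section{Transfer of an approximate inverse}
\label{sec:cheb}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
  Let $f=Kg$.  Since
  $\sup_{g'}\big(2f\cdot g'-\|g'\|_K^2\big)=\|g\|_K^2$, assumption
  \eqref{eq:transfer} implies that
  \begin{equation*}
    S:=\sup_t\big(2f\cdot\Pi t-\|t\|_B^2\big)
    \quad\text{satisfies}\quad
    \beta^{-1}\|g\|_K^2\le S\le\alpha^{-1}\|g\|_K^2 .
  \end{equation*}
  As $S$ is finite, $\Pi^Tf=Bt_0$ for some $t_0$, and $S=\|t_0\|_B^2$.  Put
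  $Y=\Pi Z\Pi^T$.  Then $f^TYf=t_0^TBZBt_0$ lies between $S/2$ and $3S/2$,
  so
  \begin{equation*}
    \frac1{2\beta}K\preceq KYK\preceq\frac3{2\alpha}K .
  \end{equation*}
  In other words, on the range of $K$ the symmetric matrix
  $X=K^{1/2}YK^{1/2}$ has its spectrum in
  $I=[\frac1{2\beta},\frac3{2\alpha}]$.

  A shifted and normalized Chebyshev polynomial $\chi$ of degree
  $O(\sqrt{\beta/\alpha}\,\log(1/\eps))$ satisfies $\chi(0)=1$ and
  $|\chi|\le\eps$ on $I$.  Write $\chi(x)=1-x\phi(x)$ and set
  $Z_\eps=\phi(YK)Y$.  This matrix is symmetric, and the three-term
  Chebyshev recurrence applies it at the stated cost.  We have
  \begin{equation*}
    K^{1/2}(g-Z_\eps Kg)=\chi(X)K^{1/2}g,\qquad
    KZ_\eps K=K-K^{1/2}\chi(X)K^{1/2}.
  \end{equation*}
  The first identity gives the error bound.  The second shows that
  $Z_{1/2}$ is an approximate inverse of $K$.
\end{proof}

\end{document}
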